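\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{predl}{Statement}
\newtheorem{prop}{Proposition}
\newtheorem{concl}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{note}{Remark}
\newenvironment{proof}{\noindent\textbf{Proof. }}{$\bigtriangleup$\medskip}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\ov}[1]{\overline{#1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\coef}{coef}
\DeclareMathOperator{\com}{com}

\begin{document}
\title{Identities in Two Variables of Lie Algebras and Pro-$p$ Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Infinite independent systems of identities in two variables are found
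for Lie algebras over any field of positive characteristic, and for
pro-$p$ groups with $p$ odd. A relatively free pro-$p$ group of rank two
with elements of order $p^k$ for all $k$ is constructed, which gives a
negative answer to Problem 14.39 of the Kourovka Notebook.
\end{abstract}

\section{Introduction}

Let $K$ be a commutative ring with a unit. An ideal of a free
$K$-algebra is a {\it T-ideal} if every endomorphism maps it into
itself. A system of identities is {\it independent} if for each of its
members there is an algebra which violates this member and satisfies all
the others. The Specht problem asks whether every system of identities
follows from a finite one. Its {\it local} form asks the same for
identities in a fixed finite number of variables; in other words, it
asks whether a free algebra of finite rank satisfies the ascending chain
condition on T-ideals. A recent survey is~\cite{Dr_survey}.

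For associative algebras the local problem has a positive solution.
This was proved by Kemer~\cite{Kemer} over infinite fields, and by
Belov-Kanel, Rowen and Vishne~\cite{BRV} over all Noetherian rings. For
Lie algebras in positive characteristic, systems without a finite basis
were found by Vaughan-Lee~\cite{VL} and Drensky~\cite{Dr}, but the
number of variables in these systems is unbounded. We know of no earlier
solution of the local problem for Lie algebras in positive
characteristic, or for Lie rings. For abstract groups an infinite
independent system in two variables was given by Adian~\cite{Adian}.

Let $p$ be a prime, and let $F$ be the free pro-$p$ group with
generators $x,y$. An element $\omega\in F$ is an {\it identity} of a
pro-$p$ group $G$ if every continuous homomorphism $F\to G$ kills it.
Identities in more variables, varieties of pro-$p$ groups, their free
groups and independent systems are defined in the same way as for
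algebras. Zubkov asked~\cite[Problem 14.39]{Kour} whether the orders of
periodic elements in a free group of a variety of pro-$p$ groups must be
bounded. For metabelian varieties they are bounded (see the same place).

In this paper we show that in general they are not, and that the local
Specht problem has a negative solution for pro-$p$ groups.

\setcounter{theo}{1}
\begin{theo}\label{th_groups}
Let $p$ be odd. There are elements $\omega_q\in F$, where
$q=p,p^2,p^3,\ldots$, with the following properties.
\begin{enumerate}
\item[1)] In the free group of rank two of some variety of pro-$p$
groups, the image of $\omega_q$ has order exactly $q$ for every $q$.
\item[2)] The system $\omega_p=1$, $\omega_{p^2}=1,\ldots$ is
independent. In particular, $F$ has an infinite strictly ascending chain
of closed verbal subgroups.
\end{enumerate}
\end{theo}

Our argument resembles the one used by Lopatin~\cite{Lop} for the algebra with the
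identity $x^3=0$. There, questions about words are matched with
questions about the algebra $R$ of invariants of generic matrices,
taken modulo decomposable elements. A word is then shown to be non-zero
by means of an explicit linear function, which kills the consequences of
the identity because certain integer multiplicities vanish modulo $p$.
The space $R^{+}/(R^{+})^2$ of~\cite{Lop} is the fibre at the origin of
the module of differentials $\Omega_R$. We use another quotient of this
module, namely $\Omega_R/dR$. We find words which correspond to the forms
$\theta^{r-1}d\theta$ for a single invariant $\theta$. Such a form is
killed by $r$ modulo $dR$, and an explicit function shows that no smaller
number kills it.

Our argument is easiest to carry out for Lie algebras. In the free Lie
algebra on $x,y$ put
$$c=[x,y],\quad e=[x,c],\quad D=(\ad x)^2(\ad c)^2,\quad
w_r=[D^{r-1}e,\,e]\quad(r\geq1).$$
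Thus $w_r$ is homogeneous of degree $6r$. Section~\ref{sec_lie} is
devoted to the following theorem.

\setcounter{theo}{0}
\begin{theo}\label{th_lie}
The Lie polynomials $w_r$ have the following properties.
\begin{enumerate}
\item[1)] If $K=\ZZ$, then in the free ring of rank two of some variety
of Lie rings the image of $w_r$ has additive order exactly $r$ for every
$r\geq1$.
\item[2)] If $K$ is a field of characteristic $p>0$, then the system
$w_p=0$, $w_{p^2}=0,\ldots$ is independent.
\end{enumerate}
Consequently, if some prime is not invertible in $K$, then the free Lie
$K$-algebra of rank two has an infinite strictly ascending chain of
T-ideals.
\end{theo}

So the theorems of~\cite{Kemer} and~\cite{BRV} have no Lie analogue in
positive characteristic or over $\ZZ$. Our arguments do not cover Lie
algebras over fields of characteristic zero, nor pro-$2$ groups.

Several ingredients are known. Central extensions of current algebras by
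$\Omega/dR$ are described by Kassel and Loday~\cite{KL}. The closest
earlier examples are Shchigolev's infinitely generated T-spaces in two
associative variables~\cite{Sh}, and the torsion coming from integral de
Rham cohomology in the lower central series of a free associative
ring~\cite{BEJKL}. In Section~\ref{sec_groups} the role of the forms is
played by symbols of the kind studied by Dennis and Stein~\cite{DS}.
Lemma~\ref{l_generic} is a case of results of Zubkov~\cite{Zub} and
Pink~\cite{Pink}; we include its proof.

\section{Lie algebras with the identities $w_r=0$}\label{sec_lie}

\subsection{General remarks}

Let $B$ be a commutative ring. We regard $B^3$ as a Lie algebra with
respect to the vector product $a\times b$. The scalar product is denoted
by $a\cdot b$, and the standard basis by ${\bf i},{\bf j},{\bf k}$. The
map $a\mapsto\ad a$ identifies $B^3$ with the algebra of alternating
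$3\times3$ matrices. The invariant $a\cdot a$ is the second coefficient
of the characteristic polynomial of $\ad a$, and the Cayley--Hamilton
identity refines to
\begin{equation}\label{e_ch}
(\ad a)^2b=(a\cdot b)\,a-(a\cdot a)\,b.
\end{equation}
This allows us to express multiplication by an invariant through words.

\begin{lemma}\label{l_absorb}
Substitute $x=a$, $y=b$, where $a,b\in B^3$. Denote the values of $c,e$
by $\ov c,\ov e$, and let $\theta=\ov e\cdot\ov e$. Then the value of
$D^{r-1}e$ is $\theta^{r-1}\ov e$.
\end{lemma}
\begin{proof}
We have $a\cdot\ov c=0$ and $\ov e=a\times\ov c$. Hence
$\theta=(a\cdot a)(\ov c\cdot\ov c)$ and
$\ov e\cdot a=\ov e\cdot\ov c=0$. By~(\ref{e_ch}), the operators
$(\ad a)^2$ and $(\ad\ov c)^2$ multiply $\ov e$ by $-a\cdot a$ and by
$-\ov c\cdot\ov c$, respectively. Both operators are $B$-linear, and the
lemma follows.
\end{proof}

In particular, every $w_r$ is an identity of $B^3$. To separate these
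identities we pass to central extensions.

Let $B=K[t]$ and $\delta=t\,\frac{d}{dt}$. Denote by $\coef_n(f)$ the
coefficient of $t^n$ in $f$. Consider the subalgebra
$$L(K)=\{a\in K[t]^3\mid a(0)\in K{\bf i}\}.$$
For an integer $q\geq1$ define a multiplication on the $K$-module
$L_q(K)=L(K)\oplus(K/qK)z$ by
$$[a+\alpha z,\;b+\beta z]=a\times b+\coef_{2q}(a\cdot\delta b)\,z.$$

\begin{predl}\label{s_lie}
$L_q(K)$ is a Lie algebra.
\end{predl}
\begin{proof}
Let $a=\sum a_it^i$. Then
$$\coef_{2q}(a\cdot\delta a)=\sum_{i+j=2q}j\,a_i\cdot a_j
=2q\sum_{i<q}a_i\cdot a_{2q-i}+q\,a_q\cdot a_q\in qK,$$
so the multiplication is alternating. For $a_1,a_2,a_3\in L(K)$ we have
$$(a_1\times a_2)\cdot\delta a_3+(a_2\times a_3)\cdot\delta a_1+
(a_3\times a_1)\cdot\delta a_2=\delta\det(a_1,a_2,a_3).$$
Since $\coef_{2q}(\delta f)=2q\coef_{2q}(f)$, the Jacobi identity holds.
\end{proof}

\begin{predl}\label{s_values}
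In the algebra $L_q(K)$ the following is true.
\begin{enumerate}
\item[a)] $r\,w_r=0$ is an identity for every $r$.
\item[b)] If $r$ divides $q$, then all values of $w_r$ lie in
$(q/r)Kz$.
\item[c)] If $r>q$, then $w_r=0$ is an identity.
\item[d)] $w_q({\bf i},\,t{\bf j})=z$.
\end{enumerate}
\end{predl}
\begin{proof}
The value of $w_r$ depends only on the components $a,b\in L(K)$ of its
arguments. By Lemma~\ref{l_absorb}, it is equal to $\lambda z$, where
$$\lambda=\coef_{2q}(\theta^{r-1}\,\ov e\cdot\delta\ov e).$$
Regard for a moment the coefficients of $\ov e$ as independent variables
over $\ZZ$. We have
$2r\,\theta^{r-1}\,\ov e\cdot\delta\ov e=\delta(\theta^r)$. Taking the
coefficient of $t^{2q}$ and cancelling $2$, we obtain
$$r\lambda=q\coef_{2q}(\theta^r).$$
If $r$ divides $q$, we can cancel $r$ as well. These equalities hold in
a polynomial ring over $\ZZ$, so they remain true over $K$. This proves
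$a)$ and $b)$.

The vectors $a(0)$ and $b(0)$ are multiples of ${\bf i}$. Therefore
$\ov c$, $\ov e$ and $\delta\ov e$ are divisible by $t$, and
$\theta^{r-1}\,\ov e\cdot\delta\ov e$ is divisible by $t^{2r}$. This
gives $c)$.

For $a={\bf i}$, $b=t{\bf j}$ we have $\ov c=t{\bf k}$,
$\ov e=-t{\bf j}$, $\theta=t^2$. Hence
$\theta^{q-1}\,\ov e\cdot\delta\ov e=t^{2q}$, and $d)$ follows.
\end{proof}

\subsection{The case of Lie rings}

\begin{prop}\label{p_rings}
In the free ring of rank two of the variety generated by all the rings
$L_q(\ZZ)$, $q\geq1$, the element $w_r$ has order $r$.
\end{prop}
\begin{proof}
By part $a)$ of Statement~\ref{s_values}, the order divides $r$. By part
$d)$, the polynomial $w_r$ takes a value of order $r$ in $L_r(\ZZ)$.
\end{proof}

\subsection{The case of characteristic $p$}

\begin{prop}\label{p_fields}
Let $K$ be a field of characteristic $p>0$, and let $j,k\geq1$. Then
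$L_{p^k}(K)$ satisfies the identity $w_{p^j}=0$ if and only if $j\neq k$.
\end{prop}
\begin{proof}
Here $K/p^kK=K$. Apply Statement~\ref{s_values}: part $b)$ for $j<k$,
part $c)$ for $j>k$, and part $d)$ for $j=k$.
\end{proof}

Propositions~\ref{p_rings} and~\ref{p_fields} give parts 1) and 2) of
Theorem~\ref{th_lie}. If a prime $p$ is not invertible in a ring $K$,
then $K$ maps onto a field $K'$ of characteristic $p$. The algebras
$L_{p^k}(K')$, regarded as $K$-algebras, show that the T-ideals generated
by $w_p,\ldots,w_{p^k}$ increase strictly with $k$. Theorem~\ref{th_lie}
is proved.

\begin{concl}
Over a field of positive characteristic there are continuum many
varieties of Lie algebras defined by identities in two variables.
\end{concl}

\begin{note}
The algebras in Proposition~\ref{p_fields} can be replaced by
finite-dimensional ones, since $t^{2q+1}K[t]^3$ is an ideal of $L_q(K)$
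which does not contain $z$.
\end{note}

\section{Relatively free pro-$p$ groups}\label{sec_groups}

\subsection{Auxiliary results}

From now on $p$ is odd, and $q,r,m$ denote powers of $p$ greater than
$1$. We write $\com(g,h)=ghg^{-1}h^{-1}$, and keep square brackets for
ring commutators. For a complete local ring $A$, the kernel of reduction
of $SL_2(A)$ modulo the maximal ideal is denoted by $SL_2^1(A)$.

Let $E$ be a finite extension of $\QQ_p$ inside a fixed algebraic
closure, and suppose that $E$ contains the group $\mu_m$ of $m$-th roots
of unity. Denote by $\OO$ its ring of integers, by $v$ its valuation, and
by $(a,b)_{E,m}\in\mu_m$ the Hilbert symbol. We need the following
standard facts (see~\cite[Chapter XIV]{Serre}).
\begin{enumerate}
\item[$(A)$] The symbol is multiplicative in each argument, and
$(1-a,a)_{E,m}=1$. Since $m$ is odd, $(a,-1)_{E,m}=(a,a)_{E,m}=1$. In
particular, the symbol is skew-symmetric.
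\item[$(B)$] $(a,b)_{E,m}=1$ if and only if $b$ is a norm from
$E(a^{1/m})$.
\item[$(C)$] $(a,b)_{E,m}^{\,m/p}=(a,b)_{E,p}$.
\item[$(D)$] If $E'/E$ is finite and $a,b\in E^{*}$, then
$(a,b)_{E',m}=(a,b)_{E,m}^{\,[E':E]}$.
\end{enumerate}
Recall also that all elements of $E$ close enough to $1$ are $m$-th
powers.

\begin{lemma}\label{l_units}
Let $\mu_p\subset E$, $a\in E$, and $\nu=\frac{p}{p-1}\,v(p)$.

1) If $v(a)>\nu$, then $1+a$ is a $p$-th power in $E$.

2) If $v(a)=\nu$, the residue field of $E$ is $\FF_p$, and $s$ is a prime
element of $E$, then $(1+a,s)_{E,p}\neq1$.
\end{lemma}
\begin{proof}
Let $\lambda=\zeta-1$, where $\zeta$ is a primitive $p$-th root of unity.
Then $v(\lambda^p)=\nu$, and $p/\lambda^{p-1}$ has residue $-1$. After
division by $\lambda^p$, the equation $(1+\lambda\xi)^p=1+a$ is monic over
$\OO$ and reduces to $\xi^p-\xi=a/\lambda^p$. In the first case it has a
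root by Hensel's Lemma. In the second case its reduction is irreducible,
so $E((1+a)^{1/p})$ is unramified of degree $p$ over $E$. A prime element
is not a norm from this field, and we apply $(B)$.
\end{proof}

For a matrix $g=(g_{ij})\in SL_2(E)$ put $\kappa(g)=g_{21}$ if
$g_{21}\neq0$, and $\kappa(g)=g_{22}$ otherwise. Kubota~\cite{Kub} proved
that
$$\sigma(g,h)=\left(\frac{\kappa(gh)}{\kappa(g)},\;
\frac{\kappa(gh)}{\kappa(h)}\right)_{E,m}$$
is a $2$-cocycle which defines a topological central extension of
$SL_2(E)$ by $\mu_m$. Denote by $G(E,m)$ the preimage of $SL_2^1(\OO)$ in
this extension. It is a pro-$p$ group.

If $g,h\in SL_2(E)$ commute, then the commutator of any of their
preimages is
$$\varepsilon_{E,m}(g,h)=\sigma(g,h)\,\sigma(h,g)^{-1}\in\mu_m.$$
Being central, it does not change when $g,h$ are conjugated by the same
element of $SL_2(E)$. The formula for $\sigma$ and facts $(A)$, $(D)$ give
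\begin{equation}\label{e_diag}
\varepsilon_{E,m}\bigl(\diag(a,a^{-1}),\diag(b,b^{-1})\bigr)
=(a,b)_{E,m}^{-2},
\end{equation}
\begin{equation}\label{e_ext}
\varepsilon_{E',m}(g,h)=\varepsilon_{E,m}(g,h)^{[E':E]}.
\end{equation}

\subsection{The group of generic matrices}

Here we obtain the group counterpart of Lemma~\ref{l_absorb}. Let $X,Y$
be generic $2\times2$ matrices with zero trace, and let $A$ be the ring of
power series over $\ZZ_p$ in their six independent entries. The matrices
$$\alpha=X^2,\quad\beta=XY+YX,\quad\gamma=Y^2$$
are scalar. Denote by $R\subset A$ the closed subring generated by these
three invariants. The matrices
$$g_X=\sqrt{1+\alpha}+X,\qquad g_Y=\sqrt{1+\gamma}+Y$$
lie in $SL_2^1(A)$, where square roots are given by the binomial series.
Let $\Gamma$ be the closed subgroup which they generate, and let
$\Gamma'$ be its closed commutator subgroup.

The module $T=R+RX+RY+RXY$ is a closed subring of $M_2(A)$ which
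contains $\Gamma$. The matrix $Z=[X,Y]=2XY-\beta$ anticommutes with $X$
and $Y$. Therefore
$$J=TZ=RZ+RXZ+RYZ+RZ^2$$
is a closed two-sided ideal of $T$, and $T/J$ is commutative. The
matrices $Z$, $XZ=\frac12[X,Z]$, $YZ=\frac12[Y,Z]$ have zero trace, and
$Z^2$ is scalar.

\begin{lemma}\label{l_generic}
$\Gamma'=\{g\in1+J\mid\det g=1\}$.
\end{lemma}
\begin{proof}
Denote the right-hand side by $H$. Since $T/J$ is commutative, we have
$\Gamma'\subseteq H$. Let $1\neq g\in H$, and let $g_n$ be the lowest
non-zero homogeneous component of $g-1$ with respect to the entries of
$X,Y$. Its degree $n$ is at least $2$. From $\det g=1$ we get $\tr g_n=0$.
Hence $g_n$ is a linear combination of $Z$, $[X,Z]$, $[Y,Z]$ with
coefficients in $\ZZ_p[\alpha,\beta,\gamma]$. Further,
$$(\ad X)^2Z=4\alpha Z,\quad(\ad X)(\ad Y)Z=2\beta Z,\quad
(\ad Y)^2Z=4\gamma Z.$$
Since $p$ is odd, $g_n$ is a $\ZZ_p$-linear combination of Lie monomials
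of degree $n$ in $X,Y$. Replace each monomial by the corresponding group
commutator in $g_X,g_Y$, and each coefficient by an exponent. The product
is an element $h\in\Gamma'$ equal to $1+g_n$ modulo terms of degree
greater than $n$. Thus $h^{-1}g\in H$, and $h^{-1}g-1$ has no terms of
degree at most $n$. Repeating this step, we see that $g$ is a limit of
elements of the closed group $\Gamma'$.
\end{proof}

For odd $i\geq1$ consider the rational function
$$c_i(u)=\frac{1-u^i}{1+u^i}.$$
It satisfies $c_i(-u)=c_i(u)^{-1}$.

\begin{predl}\label{s_words}
For each odd $i$ there is an element $C_i\in F$ with the following
property. Let $\psi:F\to SL_2^1(\OO)$ be a continuous homomorphism, and
put
$$a=\psi(x)-\tfrac12\tr\psi(x),\qquad b=\psi(y)-\tfrac12\tr\psi(y).$$
Then $\psi(C_i)=c_i([a,[a,b]])$.
\end{predl}
\begin{proof}
The matrix $U=[X,Z]$ belongs to $J$ and has zero trace. So $U^2$ is
scalar, $\tr U^i=0$, and $\det(1-U^i)=\det(1+U^i)$. By
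Lemma~\ref{l_generic}, $c_i(U)\in\Gamma'$. Let $C_i$ be any preimage of
$c_i(U)$ under the epimorphism $F\to\Gamma$ given by $x\mapsto g_X$,
$y\mapsto g_Y$.

The entries of $a,b$ lie in the maximal ideal of $\OO$, and
$\psi(x)=\sqrt{1+a^2}+a$, $\psi(y)=\sqrt{1+b^2}+b$. Hence $\psi$ is the
composition of $F\to\Gamma$ with the continuous substitution $X=a$,
$Y=b$.
\end{proof}

\subsection{Relations between symbols}

We have to combine commutators of the words $C_i$ in a way that does not
depend on the field or on the substitution. For this purpose consider
all triples $(E,m,\pi)$, where $\mu_m\subset E$ and $\pi$ is a non-zero
element of the maximal ideal of $\OO$. Let $\PP$ be the product of the
groups $\mu_m$ over all such triples. It is a compact $\ZZ_p$-module,
which we write additively.

If $f,g$ belong to the multiplicative group generated by $-1$, $u$ and
all $1-u^n$, $n\geq1$, denote by $\{f,g\}\in\PP$ the element with
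coordinates $(f(\pi),g(\pi))_{E,m}$. Put
$$s_n=\{1-u^n,u\},\qquad t_{i,j}=\{1-u^i,1-u^j\}.$$
By $(A)$,
\begin{equation}\label{e_tors}
n\,s_n=\{1-u^n,u^n\}=0.
\end{equation}
Let $\KK_n$ be the closed submodule generated by $s_n,s_{n+1},\ldots$, so
that $\KK_n=\ZZ_ps_n+\KK_{n+1}$. Any given coordinate vanishes on $\KK_n$
for all large $n$, because $1-\pi^n$ is then an $m$-th power. For the same
reason it vanishes on $t_{i,j}$ whenever $i+j$ is large.

\begin{lemma}\label{l_symbols}
$t_{i,j}\equiv i\,s_{i+j}$ modulo $\KK_{i+j+1}$.
\end{lemma}
\begin{proof}
Let $a=u^i$, $b=u^j$. Since
$$\frac{1-a}{1-ab}+\frac{a(1-b)}{1-ab}=1,$$
the symbol of these two fractions is zero. Expanding it by $(A)$, we get
$$\{1-a,1-b\}=\{1-ab,a\}+\{1-a,1-ab\}+\{1-ab,1-b\},$$
that is, $t_{i,j}=i\,s_{i+j}+t_{i,i+j}+t_{i+j,j}$. Apply this formula
repeatedly to the last two summands. After $N$ rounds we obtain
$i\,s_{i+j}$, plus an element of $\KK_{i+j+1}$, plus a sum of elements
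$t_{k,l}$ with $k+l\geq i+j+N$. The last sum tends to zero in $\PP$, and
$\KK_{i+j+1}$ is closed.
\end{proof}

For even $n\geq2$ put $\rho_n=\{c_{n-1},c_1\}$.

\begin{predl}\label{s_expansion}
For every $q$ there are $a_{q,n}\in\ZZ_p$ such that
$$s_{2q}=\sum_{n\ {\rm even}}a_{q,n}\,\rho_n.$$
In each coordinate only finitely many summands are non-zero.
\end{predl}
\begin{proof}
We have $c_i=(1-u^i)^2/(1-u^{2i})$. Lemma~\ref{l_symbols}
and~(\ref{e_tors}) give
\begin{equation}\label{e_rho}
\rho_n=4t_{n-1,1}-2t_{n-1,2}-2t_{2n-2,1}+t_{2n-2,2}\equiv-4s_n
\pmod{\KK_{n+1}}.
\end{equation}
In particular, $\rho_n\in\KK_n$, which proves the last assertion.

Denote by $\xi\mapsto\ov\xi$ the involution of $\PP$ which interchanges
the coordinates $(E,m,\pi)$ and $(E,m,-\pi)$. For even $n$ we have
$\ov{s_n}=s_n$ and $\ov{\rho_n}=\{c_{n-1}^{-1},c_1^{-1}\}=\rho_n$. For odd
$n$ we have $\ov{s_n}=\{1+u^n,u\}=s_{2n}-s_n$. So the involution
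preserves every $\KK_n$.

Suppose that $\xi\in\KK_n$ and $\ov\xi=\xi$. Write $\xi=\lambda s_n+\xi'$,
where $\lambda\in\ZZ_p$, $\xi'\in\KK_{n+1}$. If $n$ is odd, then
$$2\xi=\xi+\ov\xi=\lambda s_{2n}+\xi'+\ov{\xi'}\in\KK_{n+1},$$
and hence $\xi\in\KK_{n+1}$. If $n$ is even, then by~(\ref{e_rho}) the
element $\xi+\frac{\lambda}{4}\rho_n$ belongs to $\KK_{n+1}$, and it is
again fixed by the involution. Starting from $\xi=s_{2q}$ and repeating
these steps, we obtain the required series.
\end{proof}

\subsection{The identities $\omega_q=1$}

Let $\omega_q\in F$ be any limit point of the sequence
$$\prod_{n\leq N,\ n\ {\rm even}}\com(C_{n-1},C_1)^{a_{q,n}},
\qquad N=2,4,6,\ldots,$$
where the factors are taken in increasing order of $n$. A limit point
exists because $F$ is compact. Put
$$E_q=\QQ_p(\zeta_q,s),\qquad s^8=\zeta_q-1,$$
where $\zeta_q$ is a primitive $q$-th root of unity.

\begin{prop}\label{p_groups}
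The following is true.
\begin{enumerate}
\item[a)] Every group $G(E,m)$ satisfies the identity $\omega_q^{\,q}=1$.
\item[b)] In $G(E_q,q)$ the word $\omega_q$ takes a value of order $q$.
\item[c)] The group $G(E_q,p)$ satisfies the identity $\omega_r=1$ if and
only if $r\neq q$.
\end{enumerate}
\end{prop}

The proposition will be deduced from an exact formula for the values of
$\omega_q$.

\begin{predl}\label{s_formula}
Let $\varphi:F\to G(E,m)$ be a continuous homomorphism, and let $\psi$ be
its composition with the projection onto $SL_2^1(\OO)$. Define $a,b$ as
in Statement~\ref{s_words}. Let $\pm\pi$ be the eigenvalues of
$[a,[a,b]]$, and put $E'=E(\pi)$. Then $\varphi(\omega_q)\in\mu_m$. If
$\pi=0$, then $\varphi(\omega_q)=1$; otherwise
\begin{equation}\label{e_value}
\varphi(\omega_q)^{[E':E]}=(1-\pi^{2q},\pi)_{E',m}^{-2}.
\end{equation}
\end{predl}
\begin{proof}
Put $W=[a,[a,b]]$. By Statement~\ref{s_words}, the matrices
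$\psi(C_i)=c_i(W)$ commute with each other. Therefore
$$\eta_n=\varphi(\com(C_{n-1},C_1))=\varepsilon_{E,m}(c_{n-1}(W),c_1(W))$$
belongs to $\mu_m$, and so does $\varphi(\omega_q)$.

If $\pi=0$, then $W^2=0$ and $c_i(W)=1$ for $i\geq3$. Hence $\eta_n=1$ for
$n\geq4$. Since also $\eta_2=1$, we get $\varphi(\omega_q)=1$.

If $\pi\neq0$, then $W$ is conjugate to $\diag(\pi,-\pi)$ by an element of
$SL_2(E')$. This conjugation takes $c_i(W)$ to
$\diag(c_i(\pi),c_i(\pi)^{-1})$. By~(\ref{e_diag}) and~(\ref{e_ext}),
$$\eta_n^{[E':E]}=(c_{n-1}(\pi),c_1(\pi))_{E',m}^{-2}.$$
The symbol on the right is the coordinate $(E',m,\pi)$ of $\rho_n$. Since
$[E':E]\leq2$ and $m$ is odd, it follows that $\eta_n=1$ for almost all
$n$. Thus $\varphi(\omega_q)=\prod_n\eta_n^{a_{q,n}}$, and
Statement~\ref{s_expansion} gives~(\ref{e_value}).
\end{proof}

We turn to Proposition~\ref{p_groups}.

\medskip
\begin{proof}
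Squaring is an automorphism of $\mu_m$. Hence, for $\pi\neq0$, the order
of $\varphi(\omega_q)$ is equal to the order of the symbol
$(1-\pi^{2q},\pi)_{E',m}$. Substitutions with $\pi=0$ give the value $1$
and can be ignored.

$a)$ By~(\ref{e_tors}), the order of the symbol divides $2q$. Being a
power of $p$, it divides $q$.

$b)$ The field $E=E_q$ is totally ramified over $\QQ_p$, and $s$ is a
prime element. Normalize $v$ by $v(s)=1$. Then $v(p)=8q(p-1)/p$, so in
Lemma~\ref{l_units} we have $\nu=8q$. Take
$$a=\frac s2\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad
b=s^2\begin{pmatrix}0&1\\1&0\end{pmatrix},$$
and let $\varphi$ send $x,y$ to any preimages of $\sqrt{1+a^2}+a$ and
$\sqrt{1+b^2}+b$. Then $[a,[a,b]]=s^2b$, so $\pi=s^4$ and $E'=E$. By
Lemma~\ref{l_units},
\begin{equation}\label{e_nonzero}
(1-\pi^{2q},\pi)_{E,p}=(1-s^{8q},s)_{E,p}^{4}\neq1.
\end{equation}
By $(C)$, the symbol $(1-\pi^{2q},\pi)_{E,q}$ has order $q$.

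$c)$ The same matrices $a,b$ and formula~(\ref{e_nonzero}) show that
$\omega_q$ is not an identity of $G(E_q,p)$. Now let $r\neq q$, and
consider an arbitrary substitution in this group with $\pi\neq0$.

If $r<q$, then $r$ divides $q/p$. By $(C)$ and~(\ref{e_tors}),
$$(1-\pi^{2r},\pi)_{E',p}=(1-\pi^{2r},\pi)_{E',q}^{\,q/p}=1.$$

Let $r>q$, and extend $v$ to $E'$. The entries of $a,b$ are divisible by
$s$, so the entries of $[a,[a,b]]$ are divisible by $s^3$, and
$v(\pi)\geq3$. Hence $v(\pi^{2r})\geq6pq>8q$. By Lemma~\ref{l_units},
$1-\pi^{2r}$ is a $p$-th power in $E'$, and the symbol is again trivial.
\end{proof}

Let $V$ be the variety of pro-$p$ groups defined by all identities which
hold in every group $G(E,m)$. By parts $a)$ and $b)$ of
Proposition~\ref{p_groups}, the element $\omega_q^{\,q}$ is an identity of
$V$, while $\omega_q^{\,q/p}$ is not. So $\omega_q$ has order $q$ in the
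free group of $V$ of rank two, and also in its free groups of all greater
ranks. Part $c)$ says that the system $\{\omega_q=1\}$ is independent.
Therefore the closed verbal subgroups of $F$ generated by
$\omega_p,\ldots,\omega_{p^k}$ increase strictly with $k$.
Theorem~\ref{th_groups} is proved.

\begin{thebibliography}{99}

\bibitem{Adian} S.~I.~Adian, Infinite irreducible systems of group
identities, {\it Izv. Akad. Nauk SSSR Ser. Mat.} 34 (1970), 715--734.

\bibitem{BRV} A.~Belov-Kanel, L.~Rowen, U.~Vishne, Specht's problem for
associative affine algebras over commutative Noetherian rings, {\it
Trans. Amer. Math. Soc.} 367 (2015), 5553--5596.

\bibitem{BEJKL} S.~Bhupatiraju, P.~Etingof, D.~Jordan, W.~Kuszmaul,
J.~Li, Lower central series of a free associative algebra over the
integers and finite fields, {\it J. Algebra} 372 (2012), 251--274.

\bibitem{DS} R.~K.~Dennis, M.~R.~Stein, $K_2$ of discrete valuation
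rings, {\it Adv. Math.} 18 (1975), 182--238.

\bibitem{Dr} V.~Drensky, Identities in Lie algebras, {\it Algebra i
Logika} 13 (1974), 265--290.

\bibitem{Dr_survey} V.~Drensky, Finite basis problem for varieties of
algebraic systems, arXiv:2602.18805.

\bibitem{KL} C.~Kassel, J.-L.~Loday, Extensions centrales d'alg\`ebres de
Lie, {\it Ann. Inst. Fourier} 32 (1982), no.~4, 119--142.

\bibitem{Kemer} A.~R.~Kemer, Identities of finitely generated algebras
over an infinite field, {\it Izv. Akad. Nauk SSSR Ser. Mat.} 54 (1990),
726--753.

\bibitem{Kour} E.~I.~Khukhro, V.~D.~Mazurov (eds.), {\it Unsolved
Problems in Group Theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem{Kub} T.~Kubota, Topological covering of $SL(2)$ over a local
field, {\it J. Math. Soc. Japan} 19 (1967), 114--121.

\bibitem{Lop} A.~A.~Lopatin, The algebra of invariants of $3\times3$
matrices over a field of arbitrary characteristic, {\it Comm. Algebra} 32
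(2004), 2863--2883.

\bibitem{Pink} R.~Pink, Classification of pro-$p$ subgroups of $SL_2$
over a $p$-adic ring, {\it Compositio Math.} 88 (1993), 251--264.

\bibitem{Serre} J.-P.~Serre, {\it Local Fields}, Springer, New York,
1979.

\bibitem{Sh} V.~V.~Shchigolev, Examples of T-spaces with an infinite
basis, {\it Sb. Math.} 191 (2000), 459--476.

\bibitem{VL} M.~R.~Vaughan-Lee, Varieties of Lie algebras, {\it Quart. J.
Math. Oxford} (2) 21 (1970), 297--308.

\bibitem{Zub} A.~N.~Zubkov, Non-abelian free pro-$p$-groups cannot be
represented by $2$-by-$2$ matrices, {\it Siberian Math. J.} 28 (1987),
742--747.

\end{thebibliography}

\end{document}
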